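\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\T{{\mathbb T}}
\newcommand\F{{\mathbb F}_2}
\newcommand\HH{{\mathbb H}}
\newcommand\inv{^{-1}}
\newcommand\tM{\tilde M}
\newcommand\tZ{\tilde Z}
\newcommand\cH{{\mathcal H}}
\newcommand\cI{{\mathcal I}}
\newcommand\cU{{\mathcal U}}
\newcommand\cN{{\mathcal N}}
\newcommand\cS{{\mathcal S}}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Fibers of Continuous Quotients]{The Fibers of Continuous Quotients for Actions of $SL_n(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
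Let a finite index subgroup of $SL_n(\Z)$, $n\geq3$, act by homeomorphisms on a closed $m$-manifold $M$, inducing the standard action on a quotient $\Z^n$ of $\pi_1(M)$. We prove a topological Sard theorem for the Fisher--Whyte quotient map $\psi:M\to\T^n$: all but finitely many fibers have their top mod $2$ cohomology in degree exactly $m-n$.

If the action preserves a measure of full support, or if $m=n$, then away from finitely many fibers $\psi$ is a map with connected fibers followed by a finite covering. When $m=n$ these connected fibers are acyclic. No differentiability is assumed. We also show by example that $\psi$ need not be a cohomology fibration over any open set.
\end{abstract}

\maketitle

\section{{\bf Introduction}}

Let $\Gamma<SL_n(\Z)$, $n\geq3$, be a subgroup of finite index which acts on a compact manifold $M$ and induces the standard action on a quotient $\Z^n$ of $\pi_1(M)$. Fisher and Whyte \cite{FW} constructed a continuous map $\psi:M\to\T^n$, equivariant under a subgroup of finite index. They assumed that the action lifts to the $\Z^n$ cover and preserves a measure of full support. Brown, Rodriguez Hertz and Wang \cite{BRW} later did without the measure. Unless the action contains an Anosov diffeomorphism, neither construction describes the fibers of $\psi$. In this paper we strengthen the conclusion by describing them. Here is the easiest case to state; cohomology is always \v Cech cohomology.

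\begin{corollary}\label{corollary:simple}
Let $\Gamma$ act by homeomorphisms on a closed connected $m$-manifold $M$ with $\pi_1(M)=\Z^n$, inducing the standard action on $\pi_1(M)$. Assume that $\Gamma$ preserves a finite measure of full support, or that $m=n$. Then there is a continuous surjection $\psi:M\to\T^n$, equivariant under a subgroup of finite index and inducing the identity on $\pi_1$, all of whose fibers are connected. For all but finitely many fibers, the mod $2$ cohomology is zero above degree $m-n$ and one dimensional in degree $m-n$. If $M=\T^n$, every fiber has the integral cohomology of a point.
\end{corollary}

Theorem \ref{theorem:main} allows any fundamental group that maps onto $\Z^n$. The map is then, off finitely many fibers, a map with connected fibers followed by a finite covering. The vanishing above degree $m-n$, and the nonvanishing in that degree, hold in all dimensions without an invariant measure. The blow-ups and gluings of Katok and Lewis \cite{KL} show that both the exceptional fibers and the covering are needed.

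Fisher and Whyte predicted in \cite[Section 4]{FW} that $\psi$ is well behaved away from the preimage of a finite set. They observed that this would follow from Sard's theorem if $\psi$ were smooth, and asked for a substitute. As a first test they conjectured that $m\geq n$; see also \cite[Question 7.11]{F}. Our theorem is such a substitute, and the inequality is a by-product. In Section \ref{section:examples} we show that the strongest form of the prediction is false, even under their hypotheses: in intermediate degrees, the cohomology of almost every fiber can be infinite dimensional. The existence theorems of \cite{FW,BRW} also cover other lattices and nilmanifolds, while we treat only the standard representation. Some such restriction is necessary, since our vanishing theorem already fails for the sum of two standard representations.

Much more is known for real analytic actions. Katok and Rodriguez Hertz \cite{KR} treated actions on $\T^n$ with a large invariant measure. Rodriguez Hertz and Wang have recently classified analytic actions in dimension $n$ \cite{RW1}, following a conjecture of Fisher and Melnick \cite{FM}, and analytic actions preserving an ergodic volume \cite{RW2}. These proofs depend on derivatives. The case $m=n$ of our theorem recovers, for actions by homeomorphisms and up to acyclic maps, the punctured tori that appear in \cite{RW1}.

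The proof studies the preimages of half spaces under a lift of $\psi$ to $\R^n$. Commutative algebra determines their cohomology up to a bounded shift of the half space. In irrational directions $\Gamma$ contracts this error to zero, much as in the construction of semiconjugacies in \cite{Fr,MQ,FW}. We then pass from half spaces to points by a Radon transform of sheaves, an idea taken from \cite{Br,S}. Only countably many directions are rational, and this limits the degrees to which they can contribute.

\section{{\bf Preliminaries}}

Throughout, $n\geq3$, $V=\R^n$, $\Lambda=\Z^n$, and $\Gamma$ has finite index in $SL_n(\Z)$. It acts on $V^*$ by $\gamma\xi=\xi\circ\gamma\inv$. Every nonzero vector has unbounded $\Gamma$ orbit, and every nonzero $\Gamma$ invariant subgroup of $\Lambda$ has finite index. Manifolds are topological, and \cite{KS} is our reference for sheaves. We use the following special case of \cite[Theorem 3.2]{BRW}.

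\begin{theorem}\label{theorem:BRW}
Let $\Gamma$ act on a connected finite CW complex $X$ and let $\pi_1(X)\to\Lambda$ be onto. Suppose that the action lifts to the corresponding cover and induces the standard action on the deck group. Then the surjection is induced by a continuous map $X\to\T^n$ that is equivariant under a finite index subgroup of $\Gamma$.
\end{theorem}

Call a nonzero $\xi\in V^*$ \emph{rational} if it is a real multiple of an integral covector, and \emph{irrational} otherwise.

\begin{lemma}\label{lemma:contract}
If $\xi$ is irrational, then $\inf_{\gamma\in\Gamma}|\gamma\xi|=0$.
\end{lemma}

\begin{proof}
Two coordinates of $\xi$ have irrational ratio. The Euclidean algorithm makes them small and nonzero, and we can then reduce the other coordinates modulo one of them. So $\gamma_j\xi\to0$ for some $\gamma_j\in SL_n(\Z)$. Along a subsequence, $\gamma_j=g\gamma_j'$ with $g$ fixed and $\gamma_j'\in\Gamma$.
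\end{proof}

For a field $k$, let $R=k[\Lambda]=k[T_1^{\pm1},\dots,T_n^{\pm1}]$. The next lemma is a case of a theorem of Bergman \cite{B}.

\begin{lemma}\label{lemma:ideal}
A nonzero $\Gamma$ invariant ideal $I\subset R$ has finite codimension.
\end{lemma}

\begin{proof}
Otherwise there is a $k$-algebra map $\chi$ from $R/I$ to a field such that some $\chi(T_i)$ is transcendental over $k$. Take $0\neq f=\sum f_\lambda T^\lambda\in I$. After applying an element of $\Gamma$, no two points in the support of $f$ differ by a multiple of $e_i$. The transvections $\lambda\mapsto\lambda+\eta(\lambda)e_i$ lie in $\Gamma$ for all $\eta$ in a lattice in the annihilator of $e_i$. For these $\eta$ we have $\sum f_\lambda\chi(T^\lambda)\chi(T_i)^{\eta(\lambda)}=0$. This contradicts the linear independence of characters.
\end{proof}

An element $y\in R^b$ has a finite support in $\Lambda$, and $\deg_\xi y$ denotes the maximum of $\xi$ on it. For $f\in R$ we have $\deg_\xi(fy)=\deg_\xi f+\deg_\xi y$. A fixed matrix over $R$ raises $\deg_\xi$ by at most a constant times $|\xi|$. There is a converse.

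\begin{lemma}\label{lemma:division}
For every $R$-linear $f:R^a\to R^b$ there is a constant $c$ such that, for every $\xi$, each $y\in f(R^a)$ has a preimage $x$ with $\deg_\xi x\leq\deg_\xi y+c|\xi|$.
\end{lemma}

\begin{proof}
Treating the orthants one at a time, we may assume that $\xi$ has nonnegative coordinates. Let $P=k[T_1,\dots,T_n]$, and translate $y$ into $P^b$. The module $f(R^a)\cap P^b$ has a finite universal Gr\"obner basis $y_j=f(x_j)$. (For ideals see \cite[Chapter 1]{St}. For modules, regard the basis vectors of $P^b$ as new variables whose products are zero.) Division with respect to a monomial order refining $\deg_\xi$ gives $y=\sum p_jy_j$ with $\deg_\xi(p_jy_j)\leq\deg_\xi y$. Take $x=\sum p_jx_j$.
\end{proof}

We also need two facts from topology.

\begin{lemma}\label{lemma:soft}
A sheaf on a compact metric space whose stalks vanish off a countable set is soft. In particular it has no higher cohomology, and its global sections map onto any finite sum of stalks.
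\end{lemma}

\begin{proof}
A section over a closed set $K$ extends to a neighborhood of $K$. For some small $\delta>0$ all stalks at distance exactly $\delta$ from $K$ vanish. Cut the section off there and extend it by zero.
\end{proof}

\begin{lemma}\label{lemma:disjoint}
Let $E_1,E_2,\dots$ be disjoint connected open subsets of a closed connected $n$-manifold $M$, and let $u_i\in H_{n-1}(M;\Q)$ come from $E_i$. Then the $u_i$ lie on finitely many lines.
\end{lemma}

\begin{proof}
By transfer we may assume that $M$ is oriented. Regard $u_i$ as a class in $H^1(M;\Q)$ which vanishes outside a compact set $K_i\subset E_i$. Let $b=b_1(M)$. Discard the at most $b$ indices for which $u_i$ is not a combination of the other classes. Each remaining $u_i$ vanishes on every $E_j$, including $E_i$.

Now fix finitely many of the remaining indices, and cover $M$ by $P=\bigcup E_i$ and $Q=M\setminus\bigcup K_i$. Let $\mathcal G$ be the graph whose vertices are the components of $P$ and of $Q$, and whose edges are the components of $P\cap Q$. By Mayer--Vietoris, $H_1(\mathcal G)$ is the quotient of $H_1(M)$ by the images of $H_1(P)$ and $H_1(Q)$. So $u_i$ is a functional on $H_1(\mathcal G)$. It vanishes on circuits that avoid the vertex $E_i$, so it is given by a cochain supported on the edges at that vertex.

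The union of the embedded circuits of $\mathcal G$ has first Betti number at most $b$, so it has at most $2b$ vertices of valence three or more. If $E_i$ is not one of them, then $u_i$ is a multiple of the functional given by one edge, which takes the values $0,\pm1$ on a basis of embedded circuits. Hence our classes lie on at most $2b+3^b$ lines.
\end{proof}

\section{{\bf Main Theorem and Proof}}

Let $\Gamma$ act by homeomorphisms on a closed connected $m$-manifold $M$.

\begin{defn}
A surjection $\rho:\pi_1(M)\to\Z^n$ is standard if the induced map $H_1(M;\Z)\to\Z^n$ is $\Gamma$ equivariant. We write $\tM$ for the cover of $M$ corresponding to $\ker\rho$.
\end{defn}

\begin{theorem}\label{theorem:main}
Let $\Gamma<SL_n(\Z)$, $n\geq3$, have finite index, and let $\rho$ be standard. Then there are a finite index subgroup $\Gamma'<\Gamma$, a continuous $\Gamma'$ equivariant map $\psi:M\to\T^n$ inducing $\rho$, and a finite $\Gamma'$ invariant set $Z\subset\T^n$ of torsion points, with the following properties.
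\begin{enumerate}
\item If $p\notin Z$, then $H^j(\psi\inv(p);k)=0$ for all $j>m-n$ and all fields $k$, while $H^{m-n}(\psi\inv(p);\F)\neq0$.
\item For each $j$ and $k$, either the Leray sheaf $R^j\psi_*k$ is locally constant of finite rank on $\T^n\setminus Z$, or $H^j(\psi\inv(p);k)$ is infinite dimensional for every nontorsion point $p$.
\item Suppose that $\Gamma$ preserves a finite measure of full support, or that $m=n$. Then over $\T^n\setminus Z$ the map $\psi$ factors as
$$M\setminus\psi\inv(Z)\xrightarrow{\ \mu\ }P\xrightarrow{\ \pi\ }\T^n\setminus Z.$$
Here $P$ is a finite disjoint union of punctured tori, $\pi$ is a finite covering, and $\mu$ is a proper surjection. Every fiber $F$ of $\mu$ is connected and satisfies $H^{m-n}(F;\F)=\F$. If $m=n$, then $F$ has the integral cohomology of a point.
\end{enumerate}
The set $Z$ is empty if $H^*_c(\tM;k)$ is finite dimensional for all $k$. In (3), the covering $\pi$ has degree one if $H_1(\tM;\F)=0$.
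\end{theorem}

\noindent
To deduce Corollary \ref{corollary:simple} it remains only to check that the fiber over $z\in Z$ is connected. Let $B$ be a small open ball about $z$. Since $\pi$ has degree one, $\psi\inv(B\setminus\{z\})$ is connected. No component of $\psi\inv(B)$ lies inside $\psi\inv(z)$, for it would be open and closed in $M$. So $\psi\inv(B)$ is connected. The fiber is the nested intersection of the closures of these sets, and is therefore connected.

We divide the proof of the theorem into seven steps.

\subsection*{Step 1: The map}
We reduce to Theorem \ref{theorem:BRW}, passing to finite index subgroups freely. The manifold $M\times M$ is a finite CW complex, since it is smoothable or has dimension at least six \cite{KiS}. Each $\gamma$ has a lift $\tilde\gamma$ to $\tM$, unique up to $\Lambda$. The maps $\tilde\gamma\times\tilde\gamma$ therefore define an action of $\Gamma$ on the quotient of $\tM\times\tM$ by the diagonal $\Lambda$. So there is an equivariant $h:M\times M\to\T^n$ inducing $(a,a')\mapsto\rho(a)-\rho(a')$.

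The equivariant map $h(x,y)+h(y,w)-h(x,w)$ lifts to a map $M^3\to V$. The differences of the values of the lift form a bounded $\Gamma$ invariant set, so the map is constant. Hence $\psi(x)=h(x,x_0)$ satisfies $\psi(\gamma x)=\gamma\psi(x)+b(\gamma)$ for a cocycle $b:\Gamma\to\T^n$. Such cocycles form a compact Lie group. As $H^1(\Gamma,V)=0$ \cite[Chapter IX]{M}, its identity component consists of coboundaries. After translating $\psi$ we may thus assume that $b$ has finite order, and then $b$ vanishes on a subgroup of finite index.

For $i\neq j$ put $g_{ji}(v)=v+qv_ie_j$, with $q\geq1$ chosen so that all $g_{ji}$ lie in this subgroup. They generate a group $\Gamma'$ of finite index \cite{T}, and from now on $\Gamma=\Gamma'$. Lift $\psi$ to a proper map $\phi:\tM\to V$. Each $\gamma$ has a unique lift commuting with $\phi$, so $\Lambda\rtimes\Gamma$ acts on $\tM$ and $\phi$ is equivariant.

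\subsection*{Step 2: Half spaces up to bounded error}
Fix a coefficient field $k$. For $\xi\neq0$ and $t\in\R$ put
$$O(\xi,t)=\{x\in\tM:\xi\phi(x)<t\},$$
so that $\gamma O(\xi,t)=O(\gamma\xi,t)$. Let $A^i=H^i_c(\tM;k)$. A class in $A^i$ is \emph{carried} by an open set $O$ if it comes from $H^i_c(O;k)$.

The manifold $M$ is homotopy equivalent to a finite simplicial complex $X$ \cite{KiS}, say with $\nu$ simplices. The finitely supported cochains on the cover $\tilde X$ form a complex of finitely generated free $R$-modules with cohomology $A^*$. So $A^i$ is finitely generated, of rank at most $\nu$. Let
$$\iota=\iota^i:A^i\to U^i=\Hom_R(\Hom_R(A^i,R),R)$$
be the natural map. It is $\Lambda\rtimes\Gamma$ equivariant. Its kernel and cokernel are finitely generated torsion modules with invariant annihilators, so they are finite dimensional by Lemma \ref{lemma:ideal}. Dualizing a presentation of $\Hom_R(A^i,R)$, we realize $U^i$ as the kernel of a matrix $R^b\to R^{b'}$. This defines $\deg_\xi$ on $U^i$. We omit the index $i$ when it plays no role.

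\begin{lemma}\label{lemma:coarse}
There is a constant $c$ such that, for all $\xi\neq0$ and all $t$:
\begin{enumerate}
\item[(a)] a class in $H^i_c(O(\xi,t))$ that dies in $A^i$ dies in $H^i_c(O(\xi,t+c|\xi|))$;
\item[(b)] if $a$ is carried by $O(\xi,t)$, then $\deg_\xi\iota a<t+c|\xi|$;
\item[(c)] if $\deg_\xi\iota a<t$, then $a$ is carried by $O(\xi,t+c|\xi|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Transport $\phi$ to $\tilde X$, and let $X(\xi,t)$ be the union of the open stars of the vertices at which $\xi\phi<t$. The lifted homotopy equivalences and homotopies change $\phi$ by a bounded amount. They therefore give maps in both directions between the groups $H^*_c(O(\xi,t))$ and $H^*_c(X(\xi,t))$, each raising $t$ by a constant times $|\xi|$, whose composites are the maps induced by inclusion. Up to a shift of the same size, the finitely supported cochains of $X(\xi,t)$ are those with $\deg_\xi<t$. Thus (a) is Lemma \ref{lemma:division} for the coboundary operator.

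Choose a free module $R^e$ mapping onto the module of $i$-cocycles. For (b), represent $a$ by a cocycle of controlled degree, lift it to $R^e$ by Lemma \ref{lemma:division}, and apply the composite $R^e\to A^i\to R^b$, which is a matrix. For (c), apply Lemma \ref{lemma:division} to this composite. We obtain $a'$ with $\iota a'=\iota a$ that is carried by the required set. Finally, $\ker\iota$ is finite dimensional and $\Lambda$ invariant, so it is carried by every $O(\xi,t)$.
\end{proof}

\subsection*{Step 3: The exceptional set}
We show that $U$ is concentrated at rational points of $V$.

\begin{lemma}\label{lemma:grading}
There is a decomposition $U=\bigoplus_{z\in\Q^n}U_z$ into $k$-subspaces such that $T^\lambda U_z=U_{z+\lambda}$ and $\gamma U_z=U_{\gamma z}$.
\end{lemma}

\begin{proof}
In this proof $i,j,l$ are distinct coordinate indices. Let $w$ be $e_j$ or $e_j-e_l$, and let $g(v)=v+qv_iw$, an element of $\Gamma$. Given $u\in U$, write $fu=\iota a$ with $0\neq f\in R$. If $\xi(w)=0$, then $g$ preserves the sets $O(\xi,t)$ and the function $\deg_\xi$ on $R$. By Lemma \ref{lemma:coarse}(b),
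$$\deg_\xi(g^su)=\deg_\xi\iota(g^sa)-\deg_\xi f$$
is bounded above for $s\in\Z$. So the supports of the $g^su$ lie in finitely many cosets of $\Z w$. As $g$ is linear over $k[T^{\pm w}]$, it follows that
\begin{equation}\label{eq:finite}
\text{each $u\in U$ is killed by a nonzero polynomial in $g$ over $k[T^{\pm w}]$.}
\end{equation}

Recall that a locally finite automorphism of a vector space over a complete discretely valued field has a slope decomposition. The summand of slope $t\in\Q$ is the part on which all eigenvalues have valuation $t$. The decomposition is compatible with extension of the valued field and is preserved by commuting linear maps. Slopes of commuting automorphisms add. By \eqref{eq:finite}, $g_{ji}$ has a slope decomposition on
$$U_{[j]}=U\otimes_{k[T_j^{\pm1}]}k((T_j)).$$

We claim that the components of an element $u\in U$ lie in $U$ and do not depend on $j$. Let $L=k(T_j/T_l)((T_j))$. This valued field contains $k((T_j))$ and $k((T_l))$, with $T_j$ and $T_l$ of valuation one, and its valuation is trivial on $k(T_j/T_l)$. The maps $g_{ji}$ and $g_{li}$ are commuting $L$-linear automorphisms of $U\otimes_{k[T_j^{\pm1},T_l^{\pm1}]}L$. By \eqref{eq:finite} for $w=e_j-e_l$, the eigenvalues of $g_{ji}g_{li}\inv$ are algebraic over $k(T_j/T_l)$, and so have valuation zero. Hence $g_{ji}$ and $g_{li}$ have the same slope decomposition, and each component of $u$ lies in both $U_{[j]}$ and $U_{[l]}$. Inside $L$ we have
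$$k((T_j))[T_l^{\pm1}]\cap k((T_l))[T_j^{\pm1}]=k[T_j^{\pm1},T_l^{\pm1}].$$
So the components lie in $R^b$. They are killed by the matrix defining $U$, and the claim follows.

We now have $n$ gradings of $U$. An element has $i$-th degree $t$ if $g_{ji}$ has slope $qt$ on it, for one and hence every $j\neq i$. The $i$-th and $l$-th gradings are compatible, since they are defined by the commuting operators $g_{ji}$ and $g_{jl}$ on $U_{[j]}$. Together the gradings give the spaces $U_z$. The map $g_{ji}$ commutes with all variables other than $T_i$, and $g_{ji}(T_iu)=T_j^qT_i\,g_{ji}u$. Therefore $T^\lambda U_z=U_{z+\lambda}$.

Finally, let $u\in U_z$. The map $g_{ji}$ preserves every grading except perhaps the $j$-th, because it commutes with $g_{ji}$ and each $g_{jl}$ on $U_{[j]}$. On $U_{[l]}$ it is linear and satisfies
$$g_{lj}\,g_{ji}=g_{ji}\,g_{lj}\,g_{li}^{\,q}.$$
So $g_{ji}u$ has $j$-th degree $z_j+qz_i$. Thus $\gamma U_z=U_{\gamma z}$ for the generators of $\Gamma$.
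\end{proof}

In particular $U$ is free on a homogeneous basis. The set of $z$ with $U_z\neq0$ is invariant and has at most $\nu$ points modulo $\Lambda$. Each of these is fixed modulo $\Lambda$ by every $g_{ji}^{\nu!}$, and so lies in $(q\,\nu!)\inv\Lambda$. Let $\tZ$ be the union of these sets over all degrees and all fields, and let $Z=\tZ/\Lambda$. This is a finite invariant set of torsion points. It is empty if all the $A^i$ are finite dimensional.

From now on we define $\deg_\xi$ on $U$ by the grading, as the largest value of $\xi$ at a point where the component is nonzero. By Lemma \ref{lemma:division} this changes $\deg_\xi$ by at most a constant times $|\xi|$, so Lemma \ref{lemma:coarse} remains true. Put $U(\xi,t)=\bigoplus_{\xi(z)<t}U_z$.

\subsection*{Step 4: Removing the error}
Say that degree $i$ is \emph{tame at} $(\xi,t)$ if
\begin{enumerate}
\item[(T1)] the map $H^{i+1}_c(O(\xi,t))\to A^{i+1}$ is injective, and
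\item[(T2)] every $a\in A^i$ with $\iota a\in U^i(\xi,t)$ is carried by $O(\xi,t)$.
\end{enumerate}
Say that degree $i$ is \emph{tame} if this holds for all $(\xi,t)$.

\begin{lemma}\label{lemma:exact}
If $\xi$ is irrational, every degree is tame at $(\xi,t)$. For every $\xi\neq0$, if $a$ is carried by $O(\xi,t)$, then $\iota a\in U(\xi,t)$.
\end{lemma}

\begin{proof}
Let $\xi$ be irrational. Apply Lemma \ref{lemma:coarse} to $\gamma\xi$ and move back by $\gamma\inv$. Since the grading is equivariant, the three statements hold for $\xi$ with $c|\gamma\xi|$ in place of $c|\xi|$. By Lemma \ref{lemma:contract} this error is arbitrarily small. Every element of $H^*_c(O(\xi,t))$ or of $U(\xi,t)$ comes from some $t'<t$, so the error can be absorbed. This proves both assertions for irrational $\xi$.

For general $\xi$, the class $a$ is carried by a relatively compact open subset of $O(\xi,t)$. So there is $t'<t$ such that $a$ is carried by $O(\xi',t')$ for all $\xi'$ near $\xi$. Letting irrational $\xi'$ tend to $\xi$ gives $\deg_\xi\iota a\leq t'$.
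\end{proof}

\subsection*{Step 5: The Radon transform}
Let $S\subset V^*$ be the unit sphere. Let $K\subset V\setminus\tZ$ be a closed round ball or a point, and put $t_\xi=\min_K\xi$. For $v\in V$, the set
$$C_v=\{\xi\in S:\xi(v)\geq t_\xi\}$$
is all of $S$ if $v\in K$, and is a closed disk otherwise. Define
$$Y=\{(x,\xi)\in\tM\times S:\xi\phi(x)\geq t_\xi\}.$$
The projection $Y\to\tM$ is proper, with fiber $C_{\phi(x)}$ over $x$. The direct images of the constant sheaf are thus the constant sheaf on $\tM$ in degree $0$ and the constant sheaf on $\phi\inv(K)$ in degree $n-1$. We obtain an exact sequence, natural in $K$,
\begin{equation}\label{eq:long}
A^i\to H^i_c(Y)\to H^{i-n+1}(\phi\inv(K))\to A^{i+1}\to H^{i+1}_c(Y).
\end{equation}

We compute $H^*_c(Y)$ from the other projection $\sigma:Y\to S$. The sheaf $\cH^i=R^i\sigma_!k$ has stalk $H^i_c(\tM\setminus O(\xi,t_\xi))$ at $\xi$. Restriction from $\tM\times S$ maps the constant sheaf $A^i$ to $\cH^i$. Call the image $\cI^i$. Its stalk is $A^i$ modulo the classes carried by $O(\xi,t_\xi)$.

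Let $\cU^i$ be the direct sum, over $z\in\tZ$, of the constant sheaves $U^i_z$ on the disks $C_z$. Its stalk is $U^i/U^i(\xi,t_\xi)$. On a compact space cohomology commutes with direct sums, so $\cU^i$ has global sections $U^i$ and no higher cohomology. By Lemma \ref{lemma:exact}, $\iota$ induces a map $\cI^i\to\cU^i$. This map is onto: $\coker\iota$ is finite dimensional, so $U^i(\xi,t)$ maps onto it for large $t$, and by translation for all $t$. We have exact sequences
$$0\to\cN^i_1\to\cI^i\to\cU^i\to0,\qquad 0\to\cI^i\to\cH^i\to\cN^i_2\to0.$$
The stalk of $\cN^i_1$ at $\xi$ vanishes exactly when (T2) holds at $(\xi,t_\xi)$, and that of $\cN^i_2$ exactly when (T1) does. By Lemmas \ref{lemma:exact} and \ref{lemma:soft}, both sheaves are soft. So $\cI^i$ and $\cH^i$ have no higher cohomology, and the Leray spectral sequence gives $H^i_c(Y)=H^0(S,\cH^i)$.

The kernel of $A^i\to H^0(S,\cH^i)$ is $\ker\iota^i$. Indeed, $\iota^i$ factors through $H^0(S,\cI^i)$, and $\ker\iota^i$ is carried by every $O(\xi,t)$. So \eqref{eq:long} becomes
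\begin{equation}\label{eq:short}
0\to Q^i\to H^{i-n+1}(\phi\inv(K))\to\ker\iota^{i+1}\to0,
\end{equation}
where $Q^i=\coker(A^i\to H^0(S,\cH^i))$ has a filtration with quotients
$$H^0(S,\cN^i_1),\qquad\coker\iota^i,\qquad H^0(S,\cN^i_2).$$

We can now prove (1). The fibers of $\psi$ are homeomorphic to those of $\phi$, so take $K$ to be a point. A proper closed subset of a connected $m$-manifold has no compactly supported cohomology in degrees $i\geq m$. For such $i$ we have $\cH^i=0$ and $A^{i+1}=0$, and \eqref{eq:short} gives the vanishing. For $k=\F$ we have $\ker\iota^m=A^m=\F$, and \eqref{eq:short} with $i=m-1$ gives the nonvanishing.

For (2), put $i=j+n-1$. Suppose first that degree $i$ is tame. Then $\cH^i=\cU^i$ as quotients of the constant sheaf $A^i$. So $Q^i=\coker\iota^i$, compatibly with shrinking $K$. By \eqref{eq:short}, restriction from $\phi\inv(K)$ to the fiber over any point of $K$ is an isomorphism on $H^j$. Hence $R^j\phi_*k$ is locally constant off $\tZ$, of rank
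\begin{equation}\label{eq:rank}
\dim\coker\iota^i+\dim\ker\iota^{i+1}.
\end{equation}

Suppose instead that degree $i$ is not tame at $(\xi,t)$. Then $\xi$ is rational, and we scale it to be a primitive integral covector. A class violating (T1) or (T2) at $t$ yields a violation at every slightly smaller value. By equivariance, there is an open interval $J$ such that tameness fails at $(\xi',t')$ for all $\xi'\in\Gamma\xi$ and $t'\in J+\Z$. Let $p\in V$ have an irrational coordinate, say $p_1$. Choose $\xi'\in\Gamma\xi$ and $l\neq1$ with $\xi'(e_l)\neq0$. The numbers
$$\xi'(g_{l1}^sp)=\xi'(p)+sq\,\xi'(e_l)p_1$$
lie in $J+\Z$ for infinitely many integers $s$. So for $K=\{p\}$ one of $\cN^i_1,\cN^i_2$ has infinitely many nonzero stalks, and $Q^i$ is infinite dimensional by Lemma \ref{lemma:soft}. This proves (2).

The argument applies equally when $j<0$, where the middle term of \eqref{eq:short} is zero. We record what it gives:
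\begin{equation}\label{eq:low}
\text{for $i\leq n-2$, degree $i$ is tame and $\iota^i$ is bijective; $\iota^{n-1}$ is injective.}
\end{equation}

\subsection*{Step 6: A minimum principle}
From here on we assume the hypothesis of (3). Let $\tM^\circ=\tM\setminus\phi\inv(\tZ)$.

\begin{lemma}\label{lemma:minimum}
For all $\xi\neq0$ and all $t$, the function $\xi\phi$ is unbounded below on every component of $O(\xi,t)\cap\tM^\circ$.
\end{lemma}

\begin{proof}
We begin with the components $N$ of $\tM^\circ$. Choose $\epsilon$ so that the closed $\epsilon$-balls about the points of $\tZ$ are disjoint, and let $\Theta$ be the preimage of the complement of the open balls. As $\Theta/\Lambda$ is compact, the components meeting $\Theta$ form finitely many $\Lambda$ orbits. Any other component maps into a single ball. So if $\phi(N)$ were bounded, the sets $\gamma\phi(N)$ would have uniformly bounded diameter. Then $\phi(N)$ would be a point, and $N$ would be open and closed in $\tM$, which is absurd.

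It follows that every $N$ meets $\Theta$ in a noncompact set. The stabilizer $\Lambda_N<\Lambda$ acts cocompactly on $N\cap\Theta$, so it is nonzero. It is invariant under a finite index subgroup of $\Gamma$, so it has finite index. Choose $\ell\geq1$ with $\ell\Lambda\subset\Lambda_N$ for all $N$.

\emph{Irrational $\xi$.} Every point of $\tM^\circ$ is joined to $\Theta$ by a path in $\tM^\circ$ whose image under $\phi$ has diameter at most $2\epsilon$. By cocompactness, every $x\in\Theta$ is joined to each $x\pm\ell e_i$ by a path in $\tM^\circ$ whose image has uniformly bounded diameter. Concatenating translates of one such path, we find a constant $c'$ with the following property. For all $x\in\tM^\circ$ and $\xi\neq0$, there is a ray in $\tM^\circ$ from $x$ along which $\xi\phi\leq\xi\phi(x)+c'|\xi|$ and $\xi\phi\to-\infty$. Applying this to $\gamma x$ and $\gamma\xi$, and using Lemma \ref{lemma:contract}, proves the lemma for irrational $\xi$.

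\emph{Rational $\xi$.} Take $\xi$ primitive integral and put $f=\xi\phi-t$. Suppose that $f$ has a finite infimum $-h$ on a component $D$ of $\{f<0\}\cap\tM^\circ$. Let $D'$ be a component of $D\cap\{f<-2h/3\}$, and let $E$ be its image in $M$. We claim that
\begin{equation}\label{eq:wander}
E\cap\gamma E=\emptyset\quad\text{whenever }\gamma\xi\neq\pm\xi.
\end{equation}
Otherwise there is a point $x\in D'\cap gD'$, where $g\in\Lambda\rtimes\Gamma$ lies over $\gamma$. Choose an irrational number $s\in(1/2,1)$ and put $f'=f+s\,f\circ g\inv$. Then $f'(x)<-h$. On the frontier of $D\cap gD$ in $\tM^\circ$ one of the two summands vanishes, so $f'\geq-h$ there. The component of $\{f'<-h\}\cap\tM^\circ$ through $x$ therefore lies in $D\cap gD$, where $f'\geq-2h$. This is impossible because $\xi+s\gamma\xi$ is irrational, and the claim follows.

By \eqref{eq:wander} the open set $E$ has infinitely many disjoint translates. If $\Gamma$ preserves a finite measure of full support, this is a contradiction.

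Suppose now that $m=n$. The function $\xi\phi$ is not constant on $D'$, since otherwise $D'$ would be a component of $\tM^\circ$ and hence invariant under $\ell\Lambda$. The set $\xi(\tZ)$ is discrete. So we can choose $t_1<t_0<t_2<t-2h/3$ such that $[t_1,t_2]$ misses $\xi(\tZ)$ and $\xi\phi$ takes the value $t_0$ at a point of $D'$. Let $W\subset D'$ be the component of $\Sigma=\{t_1<\xi\phi<t_2\}$ through that point.

The complement of $\Sigma$ is the disjoint union of the complements of $O(\xi,t_2)$ and $O(-\xi,-t_1)$. For $i\leq n-2$, \eqref{eq:low} identifies the restriction $A^i\to H^i_c(\tM\setminus\Sigma)$ with the isomorphism
$$U^i\to U^i/U^i(\xi,t_2)\oplus U^i/U^i(-\xi,-t_1).$$
For $i=n-1$ the restriction is injective, by \eqref{eq:low} and the last assertion of Lemma \ref{lemma:exact}. So $H^i_c(\Sigma;k)=0$ for all $i<n$ and all $k$, and the same holds for $W$. Poincar\'e duality over $\F$ shows that $W$ is orientable. Duality over $\Q$ then shows that $W$ is rationally acyclic.

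Let $\Lambda_\xi=\Lambda\cap\ker\xi$, and let $\Lambda_W$ be the stabilizer of $W$ in $\Lambda_\xi$. We check that it has finite index. The function $\xi\phi$ is proper on $\tM/\Lambda_\xi$, so the components of $\Sigma$ that meet the level $t_0$ form finitely many $\Lambda_\xi$ orbits. Hence a finite index subgroup $\Gamma_1$ of the stabilizer of $\xi$ maps $W$ to $\Lambda_\xi$ translates of itself. Since $W$ is not closed in $\tM$, there is a compact interval $J\subset(t_1,t_2)$ such that $\xi\phi$ is nonconstant on $W_J=W\cap\{\xi\phi\in J\}$. The set $\phi(W_J)-\phi(W_J)$ is $\Gamma_1$ invariant and not contained in $\ker\xi$, so the transvections in $\Gamma_1$ make it unbounded. As $W_J/\Lambda_W$ is compact, $\Lambda_W\neq0$. Now $\Gamma_1$ preserves $\Lambda_W$ and acts on $\Lambda_\xi$ through a finite index subgroup of $SL_{n-1}(\Z)$. So $\Lambda_W$ has finite index.

Since $W$ is rationally acyclic, $W/\Lambda_W\to V/\Lambda_W$ is an isomorphism on rational homology. Thus some $u\in H_{n-1}(M;\Q)$ comes from $E$ and is mapped by $\psi$ to the class of the subtorus $\ker\xi$. The classes $\gamma u$ coming from the disjoint translates of $E$ in \eqref{eq:wander} lie on infinitely many lines. This contradicts Lemma \ref{lemma:disjoint}.
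\end{proof}

\subsection*{Step 7: The covering}
Take $k=\F$, and identify $H^{m-i}_c$ of an open subset of $\tM$ with its $i$-th homology.

\begin{lemma}\label{lemma:top}
Degree $m-1$ is tame.
\end{lemma}

\begin{proof}
Let $O=O(\xi,t)$ and $t'=t-c|\xi|$. Condition (T1) says that $O$ is connected. Every component of $O$ meets $\tM^\circ$, since $\phi$ is not constant on it. By Lemma \ref{lemma:minimum} it therefore meets $O(\xi,t')$. By Lemma \ref{lemma:coarse}(a), $O(\xi,t')$ lies in a single component of $O$. This proves (T1), for all $(\xi,t)$.

Next fix $z\in\tZ$. We claim that if $a\in A^{m-1}=H_1(\tM)$ is the class of a loop missing $\phi\inv(z)$, then the component of $\iota a$ in $U_z$ is zero. Taking this component defines a principal $U_z$ cover of $\tM$. By Lemma \ref{lemma:exact} the cover is trivial over each of the connected sets $O_\eta=O(\eta,\eta(z))$, $\eta\in S$. A section over $O_\eta$ is determined by its value at one point, and any value occurs. Moreover, a path in $O_\eta$ lies in $O_{\eta'}$ for all $\eta'$ near $\eta$. Hence the sections over the various $O_\eta$ form a covering space of $S$. As $S$ is simply connected, there is a continuous family of sections $s_\eta$. For $x\notin\phi\inv(z)$, let $\eta(x)\in S$ be dual to the direction of $z-\phi(x)$. Then $x\mapsto s_{\eta(x)}(x)$ is a section over $\tM\setminus\phi\inv(z)$, which proves the claim.

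To prove (T2), let $a$ be a loop with $\iota a\in U(\xi,t)$. Let $\Phi$ be the preimage of $\{z\in\tZ:t'\leq\xi(z)<t\}$. It is closed in $\tM$ and contained in $O$. The set $O\setminus\Phi$ is the union of $O(\xi,t')$ and $O\cap\tM^\circ$, so it is connected by (T1) and Lemma \ref{lemma:minimum}. Base $a$ outside $\Phi$. Its visits to $\Phi$ lie in finitely many disjoint subarcs, contained in $O$ and with endpoints outside $\Phi$. Replace these by paths in $O\setminus\Phi$. The new loop $a'$ differs from $a$ by a class carried by $O$, so $\iota a'\in U(\xi,t)$. By the claim, $\iota a'\in U(\xi,t')$. Lemma \ref{lemma:coarse}(c) shows that $O$ carries $a'$, and hence $a$.
\end{proof}

By Step 5, the sheaf $\cS=R^{m-n}\phi_*\F$ is locally constant on the simply connected set $V\setminus\tZ$. So it is constant there. By \eqref{eq:rank} its rank is $s=1+\dim\coker\iota^{m-1}$, which is $1$ if $H_1(\tM;\F)=0$. The higher Leray sheaves vanish off $\tZ$ by (1). For every nonempty connected open $B\subset V\setminus\tZ$ we therefore have
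$$H^m_c(\phi\inv(B))=H^n_c(B;\cS)=\F^s.$$
In particular $\tM^\circ$ has exactly $s$ components $N$. They split $\cS$ into $s$ constant summands $\cS_N$, and $H^m_c(N\cap\phi\inv(B))=H^n_c(B;\cS_N)$. Taking $B=V\setminus\tZ$ shows that each summand has rank one. It follows that $N\cap\phi\inv(B)$ is nonempty and connected for every ball $B$. So the proper map $\phi:N\to V\setminus\tZ$ has nonempty connected fibers, each with $H^{m-n}=\F$.

Let $P$ be the disjoint union of the punctured tori $(V\setminus\tZ)/\Lambda_N$, where $N$ runs over representatives of the $\Lambda$ orbits of components. Then $\phi$ induces $\mu$, and the projection $\pi$ has degree $s$.

Finally, let $m=n$ and let $F$ be a fiber of $\mu$. It is open and closed in a fiber of $\psi$, so $H^j(F;k)=0$ for all $j>0$ and all fields. By universal coefficients, $H^j(F;\Z)$ is a torsion group for $j\geq1$ and is torsion free for $j\geq2$. Since $H^1(F;\Z)$ is always torsion free, $F$ is acyclic. This completes the proof of Theorem \ref{theorem:main}. \qed

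\section{{\bf Examples}}\label{section:examples}

The proof leaves room for irregular behavior in the rational directions, and we now show that it occurs. In this section $\Gamma=SL_n(\Z)$, and $\xi$ runs over the primitive integral covectors. Let $v_\xi$ be the shortest vector with $\xi(v_\xi)=1$, so that $v_\xi\to0$ as $\xi\to\infty$.

\subsection*{Actions without a measure of full support}
Replace each point $\xi\in V^*$ by its sphere of directions, and fill the sphere with a ball $B_\xi$, much as in the example of Weinberger described in \cite{FW}. Extend the action to the balls by coning, so that the radial coordinate $\tau:B_\xi\to[0,1]$ is preserved. Adding a point at infinity gives an action on $Y\cong S^n$.

Let $d\geq1$, and let $\Gamma$ act diagonally on $(\T^n)^d$. Each $\xi$ defines a map $(\T^n)^d\to\T^d$. Choose a continuous $\beta:\T^d\times[0,1]\to\R^d$ which vanishes for $\tau=1$ and satisfies
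$$\theta+\beta(\theta,\tau)=\big(|\theta|^2+(\tau-\tfrac12)^2-\delta^2,0,\dots,0\big)$$
on a small ball of radius $2\delta$ about $(0,\frac12)$. Let $M=(\T^n)^d\times Y$. For $y\in B_\xi$ put
\begin{align*}
\gamma(x,y)&=\big(\gamma x+(\gamma v_\xi-v_{\gamma\xi})\otimes\beta(\xi(x),\tau(y)),\ \gamma y\big),\\
\psi(x,y)&=x+v_\xi\otimes\beta(\xi(x),\tau(y)).
\end{align*}
Elsewhere use the product action and the projection. These maps are continuous because $v_\xi\to0$. Since $\gamma\xi$ kills $\gamma v_\xi-v_{\gamma\xi}$, the first formula defines an action and $\psi$ is equivariant.

The part of $\psi\inv(p)$ over $B_\xi$ is homeomorphic to
$$\{(\theta,y)\in\T^d\times B_\xi:\theta+\beta(\theta,\tau(y))=\xi(p)\}.$$
So each $\xi$ with $\xi(p)=0$ contributes an open and closed copy of $S^d\times S^{n-1}$ to the fiber. There are infinitely many such $\xi$ for every torsion point $p$.

For $d=1$ we get an action on $\T^n\times S^n$ for which the fibers over a dense set have infinitely many components. So the hypothesis of (3) cannot be dropped. For $d\geq2$ the fibers over a dense set have cohomology in degree $n+d-1$, which exceeds the difference $n$ of the dimensions. So (1) fails for the sum of two standard representations, even if $Z$ is allowed to be any proper closed set.

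\subsection*{An action with a measure of full support}
Next we show that the second alternative in (2) occurs under the hypotheses of \cite{FW}. We need a local model in which the modification is nowhere dense.

Let $\HH=[0,\infty)\times\R^3$, with points $w=(r,v)$, and let $W=\T^1\times\HH$. Let $g(\theta,w)=\theta+\beta(\theta,w)$ be a circle valued Morse function on $W$ whose only critical points are a cancelling pair of indices $2$ and $3$. Here $\beta$ is real valued, with compact support in $\{r>0,\ |w|<1/2\}$. The regular interior part of every level is connected. Over some open interval $J$ the levels are $\HH\,\#\,(S^2\times S^2)$.

Consider open embeddings $e:\T^1\times(\HH\setminus0)\to W$ which satisfy $g\circ e=\theta$ and are the identity for $|w|\geq1$. Radial compression onto $\{|w|>1/2\}$ is one. We claim that there is one with dense image. Given $e$, a number $\epsilon\in(0,1)$, and a regular interior point $x$ outside the image of $e$, join $x$ to that image by a path in the regular interior part of its level which avoids $e(\{|w|\geq\epsilon\})$. Composing $e$ with a level preserving diffeomorphism supported near the path brings $x$ into the image, and does not change $e$ on $\{|w|\geq\epsilon\}$. Repeat this for a dense sequence of points, with $\epsilon\to0$ fast enough that the earlier points are retained. The limit has dense image $\Omega$.

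The inverse of $e$ extends to a continuous map $\kappa:W\to W$, equal to $(g,0)$ off $\Omega$. By uniform continuity of $e$ on $\{a\leq r\leq b\}$ for $0<a<b$, there is a sequence $r_j\downarrow0$ such that the arcs $e(\{\theta\}\times[r_{j+1},r_j]\times\{v\})$ have diameters tending to zero, uniformly in $\theta$ and $v$. Reparametrize $r$, in both source and target, so that $r_j=2^{-j}$. Now multiplying $r$ by a bounded factor moves $e(\theta,r,v)$ by an amount that tends to zero with $r$.

Spin this model: replace $r$ by $r\omega\in\R^{n+1}$, where $\omega$ is a unit vector which $\kappa$ leaves unchanged. We obtain a self-map $\kappa=(\theta+\beta,\kappa_2)$ of $\T^1\times\R^{n+1}\times\R^3$ which is the identity outside a compact set. It maps a dense open set homeomorphically onto the complement of $\T^1\times0$, and maps the rest, a compact set $E$, to $\T^1\times0$. Let $f$ be a germ of diffeomorphism of $(\R^{n+1},0)$. By the choice of parameter, $\kappa\inv\circ(1\times f\times1)\circ\kappa$ extends continuously over $E$ by
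\begin{equation}\label{eq:extend}
(\theta,r\omega,v)\mapsto\Big(\theta,\ r\,\frac{D_0f\,\omega}{|D_0f\,\omega|},\ v\Big).
\end{equation}

Let $Y_1$ be the blow-up at the origin of the torus $(V^*\oplus\R)/\Z^{n+1}$, with $\Gamma$ acting trivially on $\R$. Let $Y=Y_1\times S^3$, with the trivial action on $S^3$. The smooth action on $Y$ preserves a finite measure of full support, and it permutes the discrete set of points $y_\xi=([\xi:1],*)$, which has measure zero. Choose disjoint smooth product charts $B_\xi\cong\R^{n+1}\times\R^3$ centered at these points, with diameters tending to zero, whose $S^3$ factors all have the same germ. In these charts, each $\gamma$ has the form $f\times1$ near $y_\xi$. Define a continuous self-map $C$ of $M=\T^n\times Y$ by
$$C(x,y)=\big(x+\beta(\xi(x),y)v_\xi,\ \kappa_2(\xi(x),y)\big)\quad\text{for }y\in B_\xi,$$
and by the identity elsewhere. Let $\psi$ be its first coordinate.

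The map $C$ is bijective over the complement of the tori $\T^n\times\{y_\xi\}$, and the preimage of this complement is dense. Pull the product action back to that preimage. Near $C\inv(\T^n\times\{y_\xi\})$, the element $\gamma$ sends $(x,y)$ to
$$\big(\gamma\psi(x,y)-\beta(\theta',y')v_{\gamma\xi},\ y'\big),\qquad (\theta',y')=\kappa\inv(1\times f\times1)\kappa(\xi(x),y).$$
By \eqref{eq:extend} this extends continuously. At the points where $C$ is injective, continuity follows from compactness. We obtain an action on $M$ for which $\psi$ is equivariant. It preserves the pullback of the product measure. This measure has full support, because every nonempty open set contains the full preimage under $C$ of a nonempty open set.

If $p$ is not a torsion point, then $\xi(p)\in J$ for infinitely many $\xi$. For each of them, the part of $\psi\inv(p)$ over $B_\xi$ retracts properly onto $\HH\,\#\,(S^2\times S^2)$. It therefore has a compactly supported class of degree two which is nonzero in ordinary cohomology. These parts are disjoint and open in the fiber, so $H^2(\psi\inv(p);k)$ is infinite dimensional. Restriction from an open subset of a manifold to a compact subset has finite rank in cohomology. Hence $\psi$ is not a bundle, or even a cohomology fibration, over any open set.

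\medskip
The last action is only continuous, and we do not know whether differentiability rules out its behavior.

\begin{question}
If the action in Theorem \ref{theorem:main} is smooth, are all the sheaves $R^j\psi_*k$ locally constant off a finite set?
\end{question}

Our methods are also limited to homology. For $M=\T^3$ this loses little. Lacher \cite{L} shows that a map between closed $3$-manifolds with acyclic fibers has only finitely many fibers that are not cellular, and Corollary \ref{corollary:simple} lets us apply this to $\psi$.

\begin{question}
For an action on $\T^n$, $n\geq4$, inducing the standard action on the fundamental group, are the fibers of $\psi$ cell-like?
\end{question}

\begin{thebibliography}{BRW}

\bibitem[B]{B} G. M. Bergman, The logarithmic limit-set of an algebraic variety, Trans. Amer. Math. Soc. 157 (1971), 459--469.

\bibitem[BRW]{BRW} A. Brown, F. Rodriguez Hertz and Z. Wang, Global smooth and topological rigidity of hyperbolic lattice actions, Ann. of Math. 186 (2017), 913--972.

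\bibitem[Br]{Br} J.-L. Brylinski, Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques, Ast\'erisque 140--141 (1986), 3--134.

\bibitem[F]{F} D. Fisher, Groups acting on manifolds: around the Zimmer program, in Geometry, Rigidity, and Group Actions, Univ. Chicago Press, 2011; arXiv:0809.4849.

\bibitem[FM]{FM} D. Fisher and K. Melnick, Smooth and analytic actions of $SL(n,\R)$ and $SL(n,\Z)$ on closed $n$-dimensional manifolds, arXiv:2210.09516.

\bibitem[FW]{FW} D. Fisher and K. Whyte, Continuous quotients for lattice actions on compact spaces, Geom. Dedicata 87 (2001), 181--189; arXiv:math/0405273.

\bibitem[Fr]{Fr} J. Franks, Anosov diffeomorphisms, Proc. Sympos. Pure Math. 14 (1970), 61--93.

\bibitem[KS]{KS} M. Kashiwara and P. Schapira, Sheaves on Manifolds, Springer, 1990.

\bibitem[KL]{KL} A. Katok and J. Lewis, Global rigidity results for lattice actions on tori and new examples of volume-preserving actions, Israel J. Math. 93 (1996), 253--280.

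\bibitem[KR]{KR} A. Katok and F. Rodriguez Hertz, Rigidity of real-analytic actions of $SL(n,\Z)$ on $\T^n$: a case of realization of Zimmer program, Discrete Contin. Dyn. Syst. 27 (2010), 609--615.

\bibitem[KiS]{KiS} R. Kirby and L. Siebenmann, Foundational Essays on Topological Manifolds, Smoothings, and Triangulations, Princeton Univ. Press, 1977.

\bibitem[L]{L} R. C. Lacher, Some mapping theorems, Trans. Amer. Math. Soc. 195 (1974), 291--303.

\bibitem[M]{M} G. A. Margulis, Discrete Subgroups of Semisimple Lie Groups, Springer, 1991.

\bibitem[MQ]{MQ} G. A. Margulis and N. Qian, Rigidity of weakly hyperbolic actions of higher real rank semisimple Lie groups and their lattices, Ergodic Theory Dynam. Systems 21 (2001), 121--164.

\bibitem[RW1]{RW1} F. Rodriguez Hertz and Z. Wang, Real-analytic actions of lattices in $SL(n,\R)$ on compact $n$-manifolds, arXiv:2611.27055.

\bibitem[RW2]{RW2} F. Rodriguez Hertz and Z. Wang, Real-analytic actions of higher-rank lattices preserving an ergodic volume, arXiv:2611.27557.

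\bibitem[S]{S} P. Schapira, Tomography of constructible functions, Lecture Notes in Comput. Sci. 948, Springer, 1995, 427--435.

\bibitem[St]{St} B. Sturmfels, Gr\"obner Bases and Convex Polytopes, Amer. Math. Soc., 1996.

\bibitem[T]{T} J. Tits, Syst\`emes g\'en\'erateurs de groupes de congruence, C. R. Acad. Sci. Paris S\'er. A 283 (1976), 693--695.

\end{thebibliography}

\end{document}
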